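\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}

\title[Short exponential sums over closed geodesics]{Short exponential sums over closed geodesics\\ of hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the sum of $e^{it\ell(\gamma)}$ over the closed geodesics of length $\ell(\gamma)\le L$ on a closed hyperbolic surface. The trace formula detects cancellation in this sum for $|t|$ up to $e^{L/2}$. We prove a power saving for $e^{L/A}\le|t|\le e^{AL}$, with $A$ arbitrary, and show that cancellation persists as long as $\log|t|=o(L^{9/8})$. It follows that, on every closed hyperbolic surface: (i) the Selberg zeta function satisfies $|Z(1+it)|^{\pm1}\ll(\log|t|)^{8/9}$, (ii) $\log Z$ obeys a subconvex bound on each line $\Re s=\sigma$ with $\frac12<\sigma<1$, and (iii) the constants in the classical bounds for the Weyl remainder and for eigenvalue multiplicities can be lowered.
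\end{abstract}

\maketitle

\section{Introduction}

Since the work of Selberg and Huber \cite{Sel,Hu}, the closed geodesics of a hyperbolic surface have been studied as analogues of the primes, with the length $\ell(\gamma)$ in the role of $\log p$. In one respect the geometric theory is ahead: apart from real zeros, the Selberg zeta function satisfies the Riemann hypothesis. In another respect it is behind. Vinogradov's method gives a power saving in $\sum_{n\le x}n^{it}$ and $\sum_{p\le x}p^{it}$ when $|t|$ is any fixed power of $x$. It leads to the Vinogradov--Korobov bound $\zeta(1+it)\ll(\log|t|)^{2/3}$ and to Richert's bound inside the critical strip (see \cite{Ri} and \cite[Chapter~8]{IK}). The method relies on the additive structure of the integers, and the length spectrum of a general surface has no such structure. This leaves the following question.

\medskip
\noindent{\bf Problem:} \emph{On an arbitrary closed hyperbolic surface, does $\sum_{\ell(\gamma)\le L}e^{it\ell(\gamma)}$ exhibit cancellation when $|t|$ is an arbitrarily large power of the number of terms?}
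\medskip

The known techniques apply to sums that are long compared with the frequency. The spectral side of the trace formula bounds a smoothed version of the sum by $O(e^L/|t|+|t|e^{L/2})$, which becomes trivial at $|t|=e^{L/2}$. Dolgopyat's estimates \cite{D} extend to variable curvature, where they give error terms and counts in exponentially short intervals \cite{PS,PeS}, but they require $L\ge B\log|t|$ with $B$ large. Arithmetic surfaces can be treated with additional tools (see \cite{Iw,LS,Ko}). For a general surface we know of no earlier estimate in the range $|t|\ge e^{L/2}$.

The same threshold appears in spectral theory. The remainder in Weyl's law, and hence the multiplicity of the eigenvalue $\frac14+T^2$, is $O(T/\log T)$ by results of Hejhal, B\'erard and Randol \cite{He,Be,Ra}; see \cite{Sa} for a discussion. The implied constant is determined by the length of the longest geodesics that one can afford in the trace formula. When their contribution is bounded in absolute value, this length is $(2+o(1))\log T$.

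In this paper we answer the question affirmatively, with a saving that depends polynomially on $L/\log|t|$. The difficulty is one of resolution. Mixing locates the elements of the fundamental group up to an error $e^{-\kappa L}$, where $\kappa$ is small, whereas the phase responds to displacements of size $1/|t|$. We therefore prove a bilinear estimate which holds wherever the points are placed below the scale at which they are equidistributed.

Section~\ref{sec:main} contains the statements. In Section~\ref{sec:geom} we express sums over closed geodesics as averages of bilinear sums. Section~\ref{sec:poly} collects estimates for polynomial phases, and Section~\ref{sec:bil} proves the bilinear estimate. The main theorem and its corollaries are deduced in Section~\ref{sec:final}.

\section{Statement of the main results}\label{sec:main}

Let $M=\Gamma\backslash\mathbb H$ be a closed hyperbolic surface, where $\Gamma$ is a torsion-free cocompact lattice in $G=\mathrm{PSL}_2(\R)$. Closed geodesics are oriented and need not be primitive, so they correspond to the nontrivial conjugacy classes of $\Gamma$. We write $\ell(\gamma)$ for the length of $\gamma$ and $\ell_0(\gamma)$ for the length of the underlying primitive geodesic, and we set
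\[
\Psi(L,t)=\sum_{\ell(\gamma)\le L}\ell_0(\gamma)\,e^{it\ell(\gamma)}.
\]
The prime geodesic theorem \cite{Hu,He} states that, for some $\kappa=\kappa(M)>0$,
\begin{equation}\label{pgt}
\Psi(L,0)=e^L+O\big(e^{(1-\kappa)L}\big).
\end{equation}

\begin{maintheorem}\label{thmA}
For every closed hyperbolic surface there are $C,c>0$ such that
\[
|\Psi(L,t)|\le Ce^L\Big(|t|^{-c}+\exp\Big(-\frac{cL^9}{(\log|t|)^8}\Big)\Big)
\]
for all $L\ge1$ and $|t|\ge2$.
\end{maintheorem}

In particular, $\Psi(L,t)\ll e^{(1-c/A^8)L}$ when $A\ge1$ and $e^{L/A}\le|t|\le e^{AL}$. By Weyl's criterion, the lengths $\ell(\gamma)\le L$, weighted by $\ell_0(\gamma)$, equidistribute modulo $\delta_L$ whenever $\delta_L\to0$ and $\log(1/\delta_L)=o(L^{9/8})$.

Our first application concerns the Selberg zeta function
\[
Z(s)=\prod_{\gamma\ \mathrm{primitive}}\ \prod_{k\ge0}\big(1-e^{-(s+k)\ell(\gamma)}\big).
\]
It is entire and has no nonreal zeros with $\Re s>\frac12$. Moreover (see \cite[Chapter~2]{He} and \cite{Ra}),
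\begin{equation}\label{apriori}
\log Z(\sigma+it)\ll_\vep|t|\qquad\text{for }\sigma\ge\tfrac12+\vep,\ |t|\ge1.
\end{equation}
Convexity gives $\log Z(\sigma+it)\ll|t|^{2(1-\sigma)+\vep}$ for $\frac12<\sigma\le1$, and truncating the Euler product gives $|Z(1+it)|^{\pm1}\ll\log|t|$. We improve both estimates.

\begin{maincorollary}\label{corB}
For every closed hyperbolic surface there is $C>0$ such that, for $|t|\ge16$ and $\frac34\le\sigma\le1$,
\[
|Z(1+it)|^{\pm1}\le C(\log|t|)^{8/9},\qquad
|\log Z(\sigma+it)|\le C|t|^{C(1-\sigma)^{9/8}}\log\log|t|.
\]
For each $\sigma\in(\frac12,1)$ there is $\theta<2(1-\sigma)$ such that $\log Z(\sigma+it)\ll|t|^\theta$.
\end{maincorollary}

Our second application is spectral. Write the eigenvalues of the Laplacian as $\frac14+r_j^2$, with $r_j\ge0$ or $r_j\in i(0,\frac12]$, and put
\[
S(T)=\#\{j:0\le r_j\le T\}-\frac{\area(M)}{4\pi}T^2.
\]
With extremal test functions, the classical argument gives the following inequality with $c=0$.

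\begin{maincorollary}\label{corC}
For every closed hyperbolic surface there is $c>0$ such that
\[
\limsup_{T\to\infty}\frac{|S(T)|\log T}{T}\le\frac{\area(M)}{4+2c}.
\]
Hence the multiplicity of $\frac14+T^2$ is at most $\big(\frac{\area(M)}{2+c}+o(1)\big)\frac T{\log T}$.
\end{maincorollary}

The order of magnitude $T/\log T$ is not improved. We have made no attempt to optimize the exponents $8/9$ and $9/8$, whose counterparts in the Vinogradov--Korobov and Richert bounds are $2/3$ and $3/2$.

\subsection*{Ingredients of the proofs}
Cutting a closed geodesic in two turns $\Psi$ into a bilinear sum, as in other work on oscillatory sums over discrete groups \cite{BD}. The phase of this sum is close to
\[
\phi_0(x,y)=x_3+y_3+2\log(1+x_2y_1)+2\log(1+x_1y_2).
\]
Let $Q=[0,\frac1{10}]^3$ and $\mathbb D=\{z\in\mathbb C^3:\max|z_i|\le\frac12\}$. Cubes always have sides parallel to the axes, and $|K|$ denotes volume. We call a positive measure $\mu$ on $Q$ \emph{$N$-diffuse} if $\mu(K)\le|K|$ for every cube $K$ of side at least $1/N$. Such a measure may be purely atomic.

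\begin{maintheorem}\label{thmD}
There are absolute constants $C,c>0$ with the following property. Let $N\ge10$, $A\ge1$ and $N\le|t|\le N^A$. Let $\phi$ be holomorphic near $\mathbb D\times\mathbb D$ and real at real points, with $|\phi-\phi_0|\le1/N$ on $\mathbb D\times\mathbb D$. Then, for all $N$-diffuse measures $\mu$ and $\nu$,
\[
\int\Big|\int e^{it\phi(x,y)}\,d\nu(x)\Big|\,d\mu(y)\le CN^{-c/A^8}.
\]
\end{maintheorem}

A nonvanishing mixed derivative, which is the nonintegrability condition of Dolgopyat's method, would not be enough here. For example, $e^{2\pi iN^2x_2y_1}=1$ for all $x,y\in N^{-1}\mathbb Z^3$. We use many Taylor coefficients of the logarithm. (For operator norm bounds with nonlinear phases on fractal sets, see \cite{CD}.)

As in Vinogradov's method, we raise the inner integral to a large power $m$. This produces phases $t\sum_l\phi(x^l,\cdot)$ indexed by $m$-tuples, and we count in two ways the phases for which there is no cancellation. On a very small cube there are only $N^{O(A^4)}$ essentially different phases. Bessel's inequality shows that, among the phases without cancellation, this number hardly grows when the cube is enlarged step by step. On a large cube, however, the phase determines its tuple through Newton's identities, so there must be at least $N^{cm}$ such phases unless they are rare. The use of power sums and of nested cubes is modelled on the classical proof of Vinogradov's mean value theorem.

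\section{Geometric aspects of closed geodesics}\label{sec:geom}

In this section $L$ is large and constants may depend on $M$.

\subsection{Coordinates and the length function}
For $x\in\R^3$ put $\lambda=e^{L/4+x_3/2}$ and
\[
g_x=\begin{pmatrix}1&0\\x_1&1\end{pmatrix}
\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix}
\begin{pmatrix}1&x_2\\0&1\end{pmatrix}
=\lambda\begin{pmatrix}1&x_2\\x_1&x_1x_2+\lambda^{-2}\end{pmatrix}.
\]
We normalize Haar measure on $G$ so that it equals $e^{L/2+x_3}dx$ in these coordinates. A hyperbolic element $g\in G$ has translation length $\ell(g)$, given by $2\cosh(\ell(g)/2)=|\tr g|$.

\begin{lemma}\label{phase}
For $x,y\in Q$ we have $\ell(g_xg_y)=L+\phi(x,y)$, where $\phi$ is holomorphic near $\mathbb D\times\mathbb D$, real at real points, and $\phi=\phi_0+O(e^{-L/2})$ on $\mathbb D\times\mathbb D$.
\end{lemma}

\begin{proof}
Multiplying the matrices gives, uniformly near $\mathbb D\times\mathbb D$,
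\[
\tr(g_xg_y)=e^{(L+x_3+y_3)/2}\big((1+x_2y_1)(1+x_1y_2)+O(e^{-L/2})\big).
\]
It remains to note that $2\operatorname{arccosh}(z/2)-2\log z$ extends holomorphically to $|z|>2$ and is $O(|z|^{-2})$.
\end{proof}

\subsection{Counting in small cubes}
We use exponential mixing of the geodesic flow \cite{Rat} in the following form. There are $\kappa_0>0$ and $k\in\mathbb N$ such that, for smooth functions $\psi,\psi'$ on $\Gamma\backslash G$ and for $x$ in a fixed bounded set,
\begin{equation}\label{mix}
\int_{\Gamma\backslash G}\psi(g)\psi'(gg_x)\,dg=\frac{\int\psi\int\psi'}{\operatorname{vol}(\Gamma\backslash G)}+O\big(e^{-\kappa_0L}\|\psi\|_{C^k}\|\psi'\|_{C^k}\big).
\end{equation}
The two unipotent factors of $g_x$ are bounded and have been absorbed into the test functions. The next lemma is the usual thickening argument \cite{Ma,EM}.

\begin{lemma}\label{count}
There is $\kappa\in(0,\frac14)$ such that, for all $p,q\in G$ and every cube $K$ of side $\Delta\ge e^{-\kappa L}$,
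\[
\#\{x\in K\cap Q:g_x\in p^{-1}\Gamma q\}\ll\Delta^3e^{L/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $K\subset Q$. The matrix $e^{-L/4}g_x$ is bounded, and three of its entries are $e^{x_3/2}$, $e^{x_3/2}x_1$ and $e^{x_3/2}x_2$. Let $U$ be a symmetric neighbourhood of the identity of radius $c\Delta$, with $c$ small. Then $Ug_KU\subset g_{K'}$, where $K'$ is the concentric cube of side $2\Delta$.

Choose a smooth probability density $\psi$ on $U$ with $\|\psi\|_{C^k}\ll\Delta^{-3-k}$, and put $\psi_p(g)=\sum_{\gamma\in\Gamma}\psi(p^{-1}\gamma g)$. After unfolding, each $\gamma$ with $p^{-1}\gamma q\in g_K$ contributes $1$ to
\[
\int_{g_{K'}}\int_{\Gamma\backslash G}\psi_p(g)\psi_q(gh)\,dg\,dh,
\]
and all other contributions are nonnegative. By \eqref{mix}, this integral is at most a constant times $\Delta^3e^{L/2}(1+\Delta^{-6-2k}e^{-\kappa_0L})$.
\end{proof}

From now on $\kappa$ is small enough for both \eqref{pgt} and Lemma~\ref{count}.

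\subsection{Closed geodesics and bilinear sums}
Let $E,E'\subset Q$ be boxes. Define $f$ on $G$ by $f(g_x)=e^{-L/2-x_3}$ for $x\in E$ and $f=0$ elsewhere, so that $f\,dg$ is the image of Lebesgue measure on $E$. Define $f'$ from $E'$ in the same way. For $p,q\in\Gamma\backslash G$ put
\[
\nu_{p,q}=\sum_{x:\,g_x\in p^{-1}\Gamma q}f(g_x)\delta_x,\qquad
\mu_{p,q}=\sum_{y:\,g_y\in q^{-1}\Gamma p}f'(g_y)\delta_y.
\]
By Lemma~\ref{count}, after division by a constant depending only on $M$, both measures are $N$-diffuse for every $N\le e^{\kappa L}$.

\begin{lemma}\label{unfold}
The image of Lebesgue measure on $E\times E'$ under $L+\phi$ has a continuous density $\varrho$. For an absolute constant $c_0>0$,
\[
\sum_\gamma\frac{\ell_0(\gamma)\varrho(\ell(\gamma))}{\sinh^2(\ell(\gamma)/2)}e^{it\ell(\gamma)}
=c_0e^{itL}\int_{(\Gamma\backslash G)^2}\iint e^{it\phi}\,d\nu_{p,q}\,d\mu_{p,q}\;dp\,dq,
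\]
where the sum runs over all closed geodesics.
\end{lemma}

\begin{proof}
The function $F=f*f'$ is continuous, and its support is a compact set of hyperbolic elements. Let $D$ be the group of the matrices $a_\ell=\operatorname{diag}(e^{\ell/2},e^{-\ell/2})$, with measure $d\ell$. The orbital integral $\mathcal O(\ell)=\int_{D\backslash G}F(p^{-1}a_\ell p)\,dp$ is continuous for $\ell>0$. Weyl's integration formula states that
\[
\int_GF(g)\,w(\ell(g))\,dg=c_0\int_0^\infty\sinh^2(\ell/2)\,\mathcal O(\ell)\,w(\ell)\,d\ell
\]
for continuous $w$. Hence $\varrho(\ell)=c_0\sinh^2(\ell/2)\mathcal O(\ell)$.

The right-hand side in the lemma, divided by $c_0$, is
\[
\int_{(\Gamma\backslash G)^2}\sum_{\gamma_1,\gamma_2\in\Gamma}f(p^{-1}\gamma_1q)f'(q^{-1}\gamma_2p)\,e^{it\ell(\gamma_1\gamma_2)}\,dp\,dq.
\]
Set $\gamma=\gamma_1\gamma_2$ and use the sum over $\gamma_1$ to unfold the integral in $q$. The result is $\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma}F(p^{-1}\gamma p)e^{it\ell(\gamma)}dp$. As in the proof of the trace formula, the conjugacy class of $\gamma$ contributes $\ell_0(\gamma)\mathcal O(\ell(\gamma))e^{it\ell(\gamma)}$.
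\end{proof}

\section{Polynomial phases}\label{sec:poly}

In this section and the next, all constants are absolute and all polynomials are real. We write $\osc_JP=\sup_JP-\inf_JP$. The \emph{diameter on $J$} of a family of polynomials is the supremum of $\osc_J(P-P')$ over pairs of its members.

We use two classical inequalities for polynomials of degree at most $d$. Markov's inequality states that on an interval of length $\rho$ the derivative of $P$ is bounded by $2d^2\rho^{-1}\sup|P|$. The Remez inequality of Brudnyi and Ganzburg \cite{BG} states that, for a cube $J\subset\R^3$ and a set $E\subset J$ of positive measure,
\begin{equation}\label{remez}
\sup_J|P|\le\big(12|J|/|E|\big)^d\sup_E|P|.
\end{equation}

\begin{lemma}\label{vdc}
If $\deg P\le d$ and $\Omega=\osc_JP\ge1$, then
\[
\Big|\int_Je^{iP(y)}dy\Big|\le45\,d\,\Omega^{-1/(2d)}|J|.
\]
\end{lemma}

\begin{proof}
We may take $J=[0,1]^3$ and assume that $\sup_J|\partial_1P|\ge\Omega/3$. By \eqref{remez}, the set where $|\partial_1P|\le\Omega^{1/2}$ has measure at most $36\,\Omega^{-1/(2d)}$. On each line parallel to the first axis, its complement splits into at most $3d$ intervals on which $\partial_1P$ is monotone. By van der Corput's first derivative test, each interval contributes at most $3\Omega^{-1/2}$.
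\end{proof}

For the rest of this section and the next we assume that
\begin{equation}\label{large}
\log N\ge C_1d^2,\qquad\text{and we put}\qquad\eta=N^{-1/(60d)}.
\end{equation}
Here $C_1$ is a sufficiently large absolute constant. It ensures that $360\,d\eta\le1$, and that every factor of the form $(Cd)^{Cd}$ occurring below is at most $N^{1/100}$.

\begin{lemma}\label{bessel}
Let $J\subset Q$ be a cube of side at least $N^{-1/2}$, and let $\sigma$ be a complex measure such that $|\sigma|$ is $N$-diffuse. Let $\mathcal F$ be a family of polynomials of degree at most $d$, of diameter at most $N^{1/4}$ on $J$, such that
\[
\Big|\int_Je^{iP}d\sigma\Big|\ge\eta|J|\qquad\text{for all }P\in\mathcal F.
\]
Then $\mathcal F$ splits into at most $8\eta^{-2}$ families of diameter at most $2N^{1/10}$ on $J$.
\end{lemma}

\begin{proof}
Suppose that $P_1,\dots,P_n\in\mathcal F$ satisfy $\osc_J(P_k-P_l)>N^{1/10}$ for $k\ne l$. It suffices to show that $n\le8\eta^{-2}$, since we may then take a maximal collection of this kind.

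Partition $J$ into equal cubes $K$ of side between $1/N$ and $2/N$. Let $g$ be the function equal to $|K|^{-1}\int_Ke^{iP_1}d\sigma$ on each $K$, so that $|g|\le1$. Put $R_k=P_k-P_1$. By Markov's inequality, $\osc_KR_k\le12d^2N^{-1/4}\le\eta/2$. Therefore
\[
\Big|\int_Jg\,e^{iR_k}dy\Big|\ge\Big|\int_Je^{iP_k}d\sigma\Big|-\frac\eta2|J|\ge\frac\eta2|J|.
\]
Add these inequalities with suitable unimodular coefficients $\omega_k$ and apply the Cauchy--Schwarz inequality. Since $N^{-1/(20d)}=\eta^3$, Lemma~\ref{vdc} gives
\[
\frac{n^2\eta^2}4\le\frac1{|J|}\int_J\Big|\sum_k\omega_ke^{iR_k}\Big|^2dy\le n+45\,d\,\eta^3n^2\le n+\frac{n^2\eta^2}8.\qedhere
\]
\end{proof}

\section{Resonance and cancellation in bilinear sums}\label{sec:bil}

We now prove Theorem~\ref{thmD}. Put
\[
m=\lceil16000A^4\rceil,\qquad d=30m.
\]
Both $\mu$ and $\nu$ have mass at most $1$. If \eqref{large} fails, then $N^{1/A^8}$ is bounded and the theorem is trivial. We therefore assume \eqref{large}.

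\subsection{Reduction to polynomials}
For $\bx=(x^1,\dots,x^m)\in Q^m$ let
\[
\Phi_\bx(y)=t\sum_{l=1}^m\phi(x^l,y).
\]
We have $|\Phi_\bx|\le3m|t|$ on $\mathbb D$. Consider a cube in $Q$ of side $\rho$. By Cauchy's estimates, the Taylor polynomial of degree $k$ of $\Phi_\bx$ at a vertex approximates $\Phi_\bx$ on the cube with error at most
\begin{equation}\label{taylor}
4m|t|\,(5\rho/2)^{k+1}.
\end{equation}

Partition $Q$ into cubes of side $\rho_0=(10\lceil|t|^{3/d}\rceil)^{-1}$, and fix one of them, $J_0$, with a vertex $y^0$. Let $P_\bx$ be the Taylor polynomial of degree $d$ of $\Phi_\bx$ at $y^0$. By \eqref{taylor}, $|\Phi_\bx-P_\bx|\le1/N$ on $J_0$. Choose a measurable unimodular function $\beta$ such that
\[
\Big|\int e^{it\phi(x,y)}d\nu(x)\Big|^m=\beta(y)\int e^{i\Phi_\bx(y)}d\nu^m(\bx),
\]
and put $\sigma=\beta\mu$. Then
\begin{equation}\label{holder}
\int_{J_0}\Big|\int e^{it\phi}d\nu\Big|^md\mu\le\int\Big|\int_{J_0}e^{iP_\bx}d\sigma\Big|\,d\nu^m(\bx)+\frac{|J_0|}N.
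\end{equation}

\subsection{There are few resonant phases}
Let $b=\lceil\eta^{-1}\rceil$ and $I=15d$. For $0\le i\le I$, take nested partitions of $J_0$ into cubes of side $\rho_i=\rho_0b^{-i}$, and let $J_i(z)$ be the cube containing $z$. We have $\frac1{20}N^{-1/10}\le\rho_0\le\frac1{10}$ and $N^{1/4}\le b^I\le2^IN^{1/4}$. Hence
\[
N^{-1/2}\le\rho_I\le\tfrac1{10}N^{-1/4}.
\]
Define
\[
F_i(\bx,z)=\frac1{|J_i(z)|}\int_{J_i(z)}e^{iP_\bx}d\sigma.
\]
We say that $\bx$ is \emph{resonant at $z$} if $|F_i(\bx,z)|\ge\eta$ for all $0\le i\le I$.

\begin{proposition}\label{few}
For each $z\in J_0$, the polynomials $P_\bx$ with $\bx$ resonant at $z$ split into at most $N^{3001A^4}$ families of diameter at most $2N^{1/10}$ on $J_0$.
\end{proposition}

\begin{proof}
Write $J_i=J_i(z)$. We start from the smallest cube $J_I$. Let $k=\lceil8A\rceil$. By \eqref{taylor}, the Taylor polynomial of degree $k$ of $\Phi_\bx$ at a vertex of $J_I$ differs from $\Phi_\bx$ by at most $1$ on $J_I$. After rescaling $J_I$ to the unit cube, this polynomial has at most $1000A^3$ coefficients, each bounded by $3m|t|\le N^{2A}$. Sort the tuples by the integer parts of these coefficients. This gives at most $N^{3000A^4}$ families of polynomials $P_\bx$, each of diameter at most $2(1000A^3+4)\le2N^{1/10}$ on $J_I$.

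Now take a family of resonant polynomials of diameter at most $2N^{1/10}$ on $J_{i+1}$. By \eqref{remez}, its diameter on $J_i$ is at most
\[
4(12b^3)^dN^{1/10}\le4\cdot96^dN^{3/20}\le N^{1/4}.
\]
Its members satisfy $|F_i|\ge\eta$. Thus Lemma~\ref{bessel} splits it into at most $8\eta^{-2}$ families of diameter at most $2N^{1/10}$ on $J_i$. We repeat this step for $i=I-1,\dots,0$. In total, the number of families is multiplied by at most $(8\eta^{-2})^I=8^{15d}N^{1/2}\le N$.
\end{proof}

\subsection{The phase determines the tuple}

\begin{proposition}\label{many}
There is a set $\mathcal E\subset Q^m$ with $\nu^m(\mathcal E)\le N^{-1/7}$ such that, for every $\bx\notin\mathcal E$,
\[
\nu^m\big\{\tilde\bx:\osc_{J_0}(P_\bx-P_{\tilde\bx})\le2N^{1/10}\big\}\le N^{-m/5}.
\]
\end{proposition}

\begin{proof}
Put $w(x)=x_2/(1+x_2y^0_1)\in[0,1]$, and write $w_l=w(x^l)$ and $\tilde w_l=w(\tilde x^l)$. Since $dw/dx_2\ge\frac12$ and $\nu$ is $N$-diffuse,
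\begin{equation}\label{slab}
\nu\{x:|w(x)-a|\le s\}\le Cs\qquad\text{for all }a\in\R,\ s\ge1/N.
\end{equation}

\emph{The exceptional set.} Let $\Pi_l=\prod_{k\ne l}|w_k-w_l|$, and let $\mathcal E$ be the set where $\min_l\Pi_l<N^{-1/3}$. The tuples with $|w_k-w_l|<1/N$ for some $k\ne l$ have measure at most $Cm^2/N$. By \eqref{slab}, $\int\max(|w-a|,1/N)^{-1/2}d\nu\le C$ for all $a$. So the integral of $\Pi_l^{-1/2}$ over the remaining tuples is at most $C^m$. It follows that
\[
\nu^m(\mathcal E)\le Cm^2/N+mC^mN^{-1/6}\le N^{-1/7}.
\]

\emph{Power sums.} For $1\le j\le m$, the formula for $\phi_0$ and Cauchy's estimates give
\[
\frac1{j!}\partial_1^jP_\bx(y^0)=t\Big(\frac{2(-1)^{j-1}}j\sum_lw_l^j+O(m3^j/N)\Big).
\]
Suppose that $\osc_{J_0}(P_\bx-P_{\tilde\bx})\le2N^{1/10}$. Apply Markov's inequality $j$ times on the edge of $J_0$ through $y^0$ in the first direction. This gives
\[
|\partial_1^j(P_\bx-P_{\tilde\bx})(y^0)|\le2N^{1/10}(2d^2/\rho_0)^m\le2N^{1/10}(40d^2)^m|t|^{1/10}.
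\]
Since $|t|\ge N$, the power sums $p_j=\sum_lw_l^j$ and $\tilde p_j=\sum_l\tilde w_l^j$ satisfy $|p_j-\tilde p_j|\le N^{-3/4}$ for $1\le j\le m$.

\emph{Roots.} The elementary symmetric functions satisfy Newton's identities $ke_k=\sum_{j=1}^k(-1)^{j-1}e_{k-j}p_j$. As $|p_j|\le m$ and $|\tilde e_k|\le2^m$, we get
\[
|e_k-\tilde e_k|\le m\max_{j<k}|e_j-\tilde e_j|+2^mN^{-3/4}.
\]
By induction, $|e_k-\tilde e_k|\le(4m)^mN^{-3/4}$ for all $k\le m$. Evaluating $\prod_k(X-w_k)-\prod_k(X-\tilde w_k)$ at $X=\tilde w_j$ shows that
\[
\prod_k|\tilde w_j-w_k|\le N^{-2/3}\qquad\text{for each }j.
\]
Let $w_l$ be the root nearest to $\tilde w_j$. Then $|\tilde w_j-w_k|\ge\frac12|w_l-w_k|$ for every $k$. If $\bx\notin\mathcal E$, we obtain
\[
|\tilde w_j-w_l|\le2^mN^{-2/3}/\Pi_l\le N^{-1/4}.
\]
Thus every $\tilde w_j$ lies in a union of $m$ intervals of length $2N^{-1/4}$ which depends only on $\bx$. By \eqref{slab}, such tuples $\tilde\bx$ have measure at most $(CmN^{-1/4})^m\le N^{-m/5}$.
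\end{proof}

\subsection{Proof of Theorem~\ref{thmD}}
Fix $z\in J_0$ and consider the families given by Proposition~\ref{few}. If a family contains some $P_\bx$ with $\bx\notin\mathcal E$, then by Proposition~\ref{many} all its tuples lie in a set of measure at most $N^{-m/5}$. The tuples of the other families lie in $\mathcal E$. By the choice of $m$,
\begin{equation}\label{rare}
\nu^m\{\bx\text{ resonant at }z\}\le N^{-1/7}+N^{3001A^4-m/5}\le\eta^2.
\end{equation}

Next fix $\bx$. With respect to normalized Lebesgue measure on $J_0$, the sequence $F_i(\bx,\cdot)$ is a martingale bounded by $1$, and $F_0=F_0(\bx)$ is constant. Stop the martingale at the first $i$ with $|F_i|<\eta$, or at $i=I$ if there is none. This gives
\[
|F_0(\bx)|\le\eta+\frac{|\{z\in J_0:\bx\text{ resonant at }z\}|}{|J_0|}.
\]
By Fubini's theorem and \eqref{rare}, $\int|F_0|\,d\nu^m\le2\eta$. So the right-hand side of \eqref{holder} is at most $3\eta|J_0|$. Summing over $J_0$ and applying H\"older's inequality, we conclude that
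\[
\int\Big|\int e^{it\phi}d\nu\Big|\,d\mu\le\eta^{1/m}=N^{-1/(1800m^2)}.
\]
Since $m\ll A^4$, the theorem follows.\qed

\section{Sums over closed geodesics and applications}\label{sec:final}

Constants may again depend on $M$.

\subsection{Proof of Theorem~\ref{thmA}}
We estimate $\Psi(L_*,t)$. Let $c\le1$ be the constant of Theorem~\ref{thmD}, and put
\[
N=\min\big(|t|,e^{\kappa L_*/2}\big),\qquad A=\frac{\log|t|}{\log N},\qquad\vep=N^{-c/A^8},\qquad\Delta=\frac{\vep^{1/6}}{10}.
\]
Then $\vep$ equals either $|t|^{-c}$ or $\exp(-c(\kappa L_*/2)^9/(\log|t|)^8)$. It therefore suffices to prove that $\Psi(L_*,t)\ll\Delta e^{L_*}$. Since $\Delta\gg1/N$, this follows from \eqref{pgt} when $N$ is bounded, so we assume that $N$ is large.

Let $L\in[L_*/2,L_*]$ and $0<H\le\frac1{10}$. We have $N\le e^{\kappa L}$, and $|\phi-\phi_0|\le1/N$ by Lemma~\ref{phase}. Apply Lemma~\ref{unfold} to
\[
E=[0,\Delta]^2\times[0,H],\qquad E'=[0,\Delta]^3.
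\]
By Theorem~\ref{thmD}, the right-hand side there is $O(\vep)$.

On $E\times E'$ we have $\phi=x_3+O(\Delta)$ and $\partial\phi/\partial x_3=1+O(e^{-L/2})$. Integrating first in $x_3$, we find that $\varrho(L+s)=\Delta^5(1+O(e^{-L/2}))$ for $C\Delta\le s\le H-C\Delta$. We also find that $\varrho(L+s)$ is at most $2\Delta^5$ for all $s$, and vanishes unless $-C\Delta\le s\le H+C\Delta$. By \eqref{pgt}, the geodesics whose length is within $C\Delta$ of $L$ or $L+H$ contribute $O(\Delta)$ to $\sum\ell_0(\gamma)e^{-\ell(\gamma)}$. Consequently
\[
\sum_{L<\ell(\gamma)\le L+H}\ell_0(\gamma)e^{-\ell(\gamma)}e^{it\ell(\gamma)}\ll\Delta^{-5}\vep+\Delta\ll\Delta.
\]
This is uniform in $H$, so partial summation gives $\Psi(L+H,t)-\Psi(L,t)\ll\Delta e^L$. We add these bounds over consecutive intervals covering $[L_*/2,L_*]$. The shorter geodesics contribute $O(e^{L_*/2})$, which is also $O(\Delta e^{L_*})$.\qed

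\subsection{Proof of Corollary~\ref{corB}}
For $\Re s>1$ we have
\[
\log Z(s)=-\sum_\gamma\frac{\ell_0(\gamma)}{\ell(\gamma)}\,\frac{e^{-s\ell(\gamma)}}{1-e^{-\ell(\gamma)}}.
\]
Let $s=\sigma+it$ with $\frac34\le\sigma\le1$, and put $\tau=\log|t|$ and $X=|t|^8$. Consider
\[
\frac1{2\pi i}\int_{\Re z=1}\log Z(s+z)\,\Gamma(z)X^z\,dz,
\]
where $\Gamma(z)$ is Euler's function. Move the part of the contour with $|\Im z|\le|t|/2$ to $\Re z=-\frac18$. By \eqref{apriori} and Stirling's formula,
\[
\log Z(s)=-\sum_\gamma\ell_0(\gamma)e^{-it\ell(\gamma)}W(\ell(\gamma))+O(1),\qquad
W(\ell)=\frac{e^{-\sigma\ell}\exp(-e^\ell/X)}{\ell(1-e^{-\ell})}.
\]
For $\ell\ge1$ we have $|W'(\ell)|\ll\ell^{-1}e^{-\sigma\ell}\exp(-e^\ell/2X)$. Let $L_0\ge1$. By partial summation and Theorem~\ref{thmA}, the geodesics of length greater than $L_0$ contribute at most a constant times
\begin{equation}\label{tail}
e^{(1-\sigma)L_0}+\int_{L_0}^\infty e^{(1-\sigma)\ell}\big(|t|^{-c}+e^{-c\ell^9/\tau^8}\big)\exp(-e^\ell/2X)\,\frac{d\ell}\ell.
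\end{equation}

For $\sigma=1$ take $L_0=\tau^{8/9}$. Then \eqref{tail} is $O(1)$. By \eqref{pgt}, the shorter geodesics contribute at most $\log L_0+O(1)$ in absolute value. Hence $|\log Z(1+it)|\le\frac89\log\tau+O(1)$, which is the first assertion.

For general $\sigma$ take $L_0=1$. For all $\ell\ge0$ we have
\[
(1-\sigma)\ell-c\ell^9/\tau^8\le C(1-\sigma)^{9/8}\tau,
\]
and also $8(1-\sigma)-c\le C(1-\sigma)^{9/8}$. So \eqref{tail} is $O(|t|^{C(1-\sigma)^{9/8}}\log\tau)$, which is the second assertion.

Finally, let $\theta(\sigma)$ be the infimum of the exponents $\theta\ge0$ with $\log Z(\sigma+it)\ll|t|^\theta$. By the Phragm\'en--Lindel\"of principle this function is convex on $(\frac12,1]$. It is at most $1$ by \eqref{apriori}, and we have shown that $\theta(\sigma)<2(1-\sigma)$ for all $\sigma<1$ close to $1$. By convexity, the strict inequality holds throughout $(\frac12,1)$.\qed

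\subsection{Proof of Corollary~\ref{corC}}
Let $h$ be even, holomorphic and $O((1+|r|)^{-3})$ in the strip $|\Im r|\le1$, and let $g(\ell)=\frac1{2\pi}\int h(r)e^{-ir\ell}dr$. The Selberg trace formula \cite{Sel,He} reads
\[
\sum_jh(r_j)=\frac{\area(M)}{4\pi}\int_\R h(r)\,r\tanh(\pi r)\,dr+\sum_\gamma\frac{\ell_0(\gamma)\,g(\ell(\gamma))}{2\sinh(\ell(\gamma)/2)}.
\]
Let $c\le\frac12$ be admissible in Theorem~\ref{thmA}, and put $L=(2+c)\log T$.

As in \cite{GG}, we use the Beurling--Selberg functions $h_\pm$ for $\chi=\mathbf 1_{[-T,T]}$; see \cite{Va} for their properties. They are even entire functions of exponential type $L$. On $\R$ they satisfy $h_-\le\chi\le h_+$ and $\int|h_\pm-\chi|=2\pi/L$. For complex $r$,
\[
h_\pm(r)-\chi(\Re r)\ll\frac{e^{L|\Im r|}}{1+L^2(|\Re r|-T)^2}.
\]
Their transforms vanish for $\ell\ge L$, and for $0<\ell<L$ they equal
\[
\frac{\sin T\ell}{\pi\ell}\,V(\ell/L)\pm\frac{\cos T\ell}L\,(1-\ell/L).
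\]
Here $V(u)=\pi u(1-u)\cot\pi u+u$, which decreases from $1$ to $0$.

We apply the trace formula to $h(r)=h_\pm(r)\,\omega(r/T^2)$, where $\omega(u)=(\sin u/u)^4$. The finitely many imaginary $r_j$ contribute $O(1)$, because $e^{L/2}\le T^2$. On the real line $0\le\omega\le1$, and $\omega(r/T^2)=1+O(T^{-2})$ for $|r|\le T$. So the two spectral sums bound $\#\{j:0\le r_j\le T\}$ from above and below, up to $O(1)$. Writing $|r|=T+(|r|-T)$, we also get
\[
\Big|\int h(r)\,r\tanh(\pi r)\,dr-T^2\Big|\le\frac{2\pi T}L+O(\log T).
\]

Multiplication by $\omega(r/T^2)$ convolves the transform with a probability density supported in $[-4T^{-2},4T^{-2}]$. Therefore, for $\ell$ at least the systole, $g(\ell)=\Re\big(e^{iT\ell}v(\ell)\big)$, where $v$ has total variation $O(1)$ and vanishes beyond $L+1$. By partial summation, the sum over closed geodesics is
\[
\ll L\max_{0\le L'\le L+1}e^{-L'/2}|\Psi(L',T)|.
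\]
For $L'\le\log T$, the expression under the maximum is $O(T^{1/2})$ by \eqref{pgt}. For $L'\ge\log T$, it is $O(e^{L/2}T^{-c})=O(T^{1-c/2})$ by Theorem~\ref{thmA}. Altogether,
\[
|S(T)|\le\frac{\area(M)\,T}{2L}+O\big(T^{1-c/2}\log T\big).
\]
This proves the first assertion. The second follows because the multiplicity of $\frac14+T^2$ is the jump of $S$ at $T$.\qed

\end{document}
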